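\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Kbar}{\overline{\mathbb{K}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gF}{\mathfrak{F}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\zbar}{\overline{z}}
\newcommand{\Sbar}{\overline{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\mbox{\rule{1.2mm}{3mm}}\par\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
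\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Limiting configurations for arbitrary algebraic degenerations\\ of harmonic bundles on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(E_s,\theta_s)$ be polystable Higgs bundles of degree $0$ on compact Riemann surfaces $X_s$, where all the data depend meromorphically on $s$. First, we prove that the solutions of the Hitchin equation converge, away from finitely many points, when $s$ goes to $0$. The rank is arbitrary, the spectral curves may vary, degenerate or be non-reduced, and $X_s$ may acquire nodes. We characterize the limit algebraically, and we prove that its parabolic weights are rational. Second, for an algebraic family of any dimension on a fixed curve, we prove that the unitary connections extend continuously to the inverse limit of all projective models of the parameter space. In general no single model is enough.
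\end{abstract}

\section{Introduction}

Let $(E,\theta)$ be a Higgs bundle of rank $r$ and degree $0$ on a compact connected Riemann surface $X$. A Hermitian metric $h$ of $E$ is harmonic if the curvature $R(h)$ of its Chern connection $\nabla_h$ satisfies
\[
 R(h)+[\theta,\theta_h^{\dagger}]=0.
\]
By Hitchin \cite{Hit} and Simpson \cite{S88}, such a metric exists exactly when $(E,\theta)$ is polystable, and $\nabla_h$ is then determined by $(E,\theta)$. We ask what happens to the solution when $(X,E,\theta)$ degenerates.

The most studied degeneration is the ray $(E,t\theta)$, $t\to\infty$. In rank two, Mazzeo, Swoboda, Weiss and Witt \cite{MSWW} proved convergence to a ``limiting configuration'' for smooth spectral curves. Mochizuki \cite{Moc} proved it for all generically regular semisimple Higgs bundles of rank two, with a rule for the parabolic weights of the limit. In higher rank, convergence was proved by Collier and Li \cite{CL} for cyclic Higgs bundles, by Fredrickson \cite{Fre} for generic spectral curves, by Mochizuki and Szab\'o \cite{MS} for locally irreducible spectral curves, and by Na \cite{Na} for a class of $\mathrm{SU}(1,2)$-Higgs bundles. The paper \cite{MS} also has uniform estimates for families of line bundles on simultaneously normalized spectral curves. For an arbitrary ray, Sagman and Smillie \cite{SS} obtained convergent subsequences.

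Rays do not describe the whole end of the moduli space. Indeed, He, Mazzeo, Na and Wentworth \cite{HMNW} showed that, already in rank two, the limits along rays do not extend the Hitchin--Simpson correspondence continuously to the usual algebraic compactification. One may also let $X$ degenerate, as in \cite{DW} for vector bundles and in \cite{Swo} for Higgs bundles of rank two.

In this paper we extend the convergence theorem of \cite{Moc} from rays in rank two to all meromorphic degenerations of $(X,E,\theta)$. We then prove a version which is uniform on the moduli space.

\subsection{Convergence along meromorphic arcs}

\subsubsection{Meromorphic families and clusters}

Let $\K$ be the field of convergent Laurent series in $s$. A {\em meromorphic family} is a Higgs bundle on a smooth projective geometrically connected curve over $\K$. It gives triples $(X_s,E_s,\theta_s)$ for small $s\neq0$. Our only assumption is that they are polystable of degree $0$. Let $h_s$ be any harmonic metrics. A ray is the case $(X,E,s^{-1}\theta)$.

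We freely replace $s$ by a root of $s$. Let $\cX$ be a model of the curves with nodal central fibre $X_0$. If $X_s=X$ is constant, we may take the product. The {\em discriminant} of $\theta_s$ is the finite set where $\theta_s$ has fewer distinct eigenvalues than it has generically. Let $D\subset X_0$ consist of the nodes and of the limits of the discriminant points.

Near a point of $X_0\setminus D$, we put two eigenvalues of $\theta_s$ in the same {\em cluster} if their difference stays bounded as $s\to0$. The clusters form a finite covering $\Sigma$ of $X_0\setminus D$. For a cluster $I$, let $\pi_I$ be its spectral projection, and let $\phi_I$ be the mean of its eigenvalues. The forms $\phi_I$ can be read off from the spectral curve, and we remove them by setting
\begin{equation}\label{eq;flat}
 \theta^{\flat}:=\theta-\sum_I\phi_I\,\pi_I .
\end{equation}
A {\em limiting configuration} is the direct image $(E_0,\theta_0,\pi_{I},h_0)$ of a wild harmonic bundle on $\Sigma$. If all the clusters have rank one, then $\theta^{\flat}=0$, and we are dealing with a unitary flat line bundle on $\Sigma$, as in \cite{MSWW,Moc}.

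\subsubsection{Convergence}

\begin{thm}[Theorem \ref{thm;arc}]\label{thm;A}
For any meromorphic family, $(E_s,\nabla_{h_s},\theta_s^{\flat},\pi_I)$ converges to a limiting configuration as $s\to0$. The convergence is in the $C^{\infty}$-sense on compact subsets of $X_0\setminus D$, up to unitary gauge transformations.
\end{thm}

No subsequence is taken, and the limit does not depend on the direction in which $s$ approaches $0$.

\subsubsection{The rule for the limit}

The limit is not determined on $X_0$ alone. In \S\ref{section;models} we insert rational curves into $X_0$, in a way which depends only on the spectral curves, and obtain a {\em prepared} model. The convergence holds on all of its components.

An {\em extension} of $E$ to a prepared model is, roughly, a vector bundle on the complement of the nodes on which $\theta^{\flat}$ and $\pi_I$ are holomorphic. At a node $xy=\nu(s)$, it has frames $(e_j)$ along one branch and $(e_j/c_j(s))$ along the other. The numbers $\pm\ord c_j/\ord\nu$ are parabolic weights on its central fibre. See \S\ref{subsection;atlas} for the definition, which involves no metric.

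\begin{thm}[Theorem \ref{thm;arc}]\label{thm;B}
On a prepared model, the limit is the unique limiting configuration whose filtered Higgs bundle is the central fibre of an extension, up to an arbitrarily small change of the weights. All of its parabolic weights are rational.
\end{thm}

Limiting configurations correspond to polystable filtered Higgs bundles of degree $0$, so this is an algebraic characterization. By the second statement, when the limit connection is flat, its monodromy around each puncture has finite order.

\subsection{Uniformity on the moduli space}

Now fix $X$, with a K\"ahler metric. Let $(E_p,\theta_p)$ be an algebraic family of polystable Higgs bundles of degree $0$, parametrized by an irreducible variety $S$. We compare the Chern connections of the harmonic metrics by
\[
 \dist(p,p'):=\inf_U\int_X\bigl|U^{\ast}\nabla_{h_{p'}}-\nabla_{h_p}\bigr|,
\]
where $U$ runs through the unitary isomorphisms $E_p\to E_{p'}$ of class $W^{1,1}$.

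\begin{thm}[Theorem \ref{thm;ZR}]\label{thm;C}
For any $\epsilon>0$, there exist a dense Zariski open subset $S^{\circ}\subset S$ and a projective compactification $\Sbar$ of $S^{\circ}$ with the following property. Every point of $\Sbar$ has a neighbourhood $V$, in the classical topology, such that $\dist(p,p')<\epsilon$ for all $p,p'\in V\cap S^{\circ}$.
\end{thm}

Thus the connections extend continuously, with values in the completion for $\dist$, to the Zariski--Riemann space $\varprojlim\Sbar(\C)$. The theorem can be applied again to the components of $S\setminus S^{\circ}$. Its proof needs the family only on a generically finite cover of $S$, so $S$ may be the moduli space of stable Higgs bundles itself. Hence the discontinuity found in \cite{HMNW} can be made as small as we like, for the connections, by algebraic blowing up. We show in \S\ref{subsection;example} that $\Sbar$ cannot in general be chosen independently of $\epsilon$.

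\subsection{Method}

On a prepared model, the curvature is bounded away from the nodes, and its integral over the deep parts of the necks is small. This comes from a variant of the estimates in \cite{S90,Moc,SS}, and it gives a limit along some sequence $s_i$. By H\"ormander's method, we describe the convergence along $s_i$ with frames of bounded degree. This use of $L^2$-estimates to make an analytic limit algebraic is in the spirit of Donaldson and Sun \cite{DS}.

The convergence of such frames is detected by finitely many algebraic functions. The curve selection lemma therefore reproduces it for all small $s$. The new frames give approximate solutions, which we compare with $h_s$ by a refinement of Simpson's inequality \cite[Lemma 3.1]{S88}. The method gives no rate of convergence. It characterizes the weights, but it does not give a closed formula such as the one in \cite{Moc}.

\section{Asymptotic decoupling}\label{section;local}

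We set $q:=r!$ and $\Delta(\rho):=\{|z|<\rho\}$. The letter $C$ denotes constants which may change from line to line.

\subsection{Preliminary}

We use three known facts. In the first two, $(E,f\,dz,h)$ is a harmonic bundle on $\Delta(\rho)$.
\begin{description}
\item[(F1)] If the eigenvalues of $f$ are bounded by $M$, then $|f|_h\leq C(M+1)$ on $\Delta(\rho/2)$, where $C=C(r,\rho)$. See \cite[Proposition 2.1]{Moc}.
\item[(F2)] If $|f|_h\leq A$, there is a holomorphic frame on $\Delta(\rho/2)$ whose Gram matrix and its inverse are bounded in $C^k$ in terms of $r,\rho,A,k$, for every $k$. This is the standard consequence of a curvature bound and elliptic regularity.
\item[(F3)] A Higgs bundle on a compact Riemann surface with non-empty boundary has a harmonic metric with any given smooth boundary value. See \cite{Don} and \cite[\S2.3]{MS}.
\end{description}

For a holomorphic bundle on a disc, with any metric $h$ and any endomorphism $f$, define $\gF=\gF(h,f)$ by $R(h)+[f,f_h^{\dagger}]\,dz\,d\zbar=\gF\,dz\,d\zbar$. A holomorphic section $G$ with $fG=0$ satisfies
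\begin{equation}\label{eq;Bochner}
 \del_z\del_{\zbar}|G|^2=|\nabla_zG|^2+|f^{\dagger}G|^2-h(\gF G,G).
\end{equation}
Let $h'$ and $h$ be two metrics of $E$. For $1\leq l\leq r$, let $G_l$ be the identity map from $\bigwedge^l(E,h')$ to $\bigwedge^l(E,h)$. It is a holomorphic section of a Hermitian bundle of homomorphisms, and it is killed by the induced action of $f$. We set
\[
 u_l:=\log|G_l|^2,\qquad
 Q_l:=\frac{|\nabla_zG_l|^2+|f^{\dagger}G_l|^2}{|G_l|^2}-|\del_zu_l|^2\geq0 .
\]
Let $U:(E,h')\to(E,h)$ be the unitary factor in the polar decomposition of $G_1$.

\begin{lem}\label{lem;polar}
With $C$ depending only on $r$, we have
\begin{gather}
 \del_z\del_{\zbar}u_l\geq Q_l-C\bigl(|\gF(h,f)|_h+|\gF(h',f)|_{h'}\bigr),\label{eq;sub}\\
 |\nabla U|+|fU-Uf|\leq C\sum_{l=1}^r\bigl(Q_l^{1/2}+|du_l|\bigr).\label{eq;polar}
\end{gather}
\end{lem}
\pf
The first inequality follows from (\ref{eq;Bochner}). The second is pointwise. Choose orthonormal bases in which $g:=G_1$ is $\diag(\mu_1,\ldots,\mu_r)$ with $\mu_1\geq\cdots\geq\mu_r>0$, so that $U=1$. For a matrix $\gamma$, let $N(\gamma)$ be the sum over $l$ of the norm of the derivative of $\bigwedge^lg$ in the direction $\gamma$, divided by $|\bigwedge^lg|$. Note that $|\bigwedge^lg|$ is comparable to $\mu_1\cdots\mu_l$.

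For $j\neq k$ and $l=\min(j,k)$, the minor with rows $1,\ldots,l-1,j$ and columns $1,\ldots,l-1,k$ has derivative $\mu_1\cdots\mu_{l-1}\gamma_{jk}$. The leading principal minor of size $l$ has derivative $\mu_1\cdots\mu_l\sum_{j\leq l}\gamma_{jj}/\mu_j$. Hence
\[
 |\gamma_{jk}|\leq C(\mu_j+\mu_k)N(\gamma)\qquad\mbox{for all }j,k.
\]
The derivative of $U$ in the direction $\gamma$ has entries $(\gamma_{jk}-\overline{\gamma_{kj}})/(\mu_j+\mu_k)$. Taking $\gamma=\nabla g$ bounds $\nabla U$.

Let $A'$ and $A$ be the matrices of $f$ in the source and in the target, so that $Ag=gA'$. For $\gamma=A^{\dagger}g-gA'^{\dagger}$, we find $\overline{\gamma_{kj}}=(\mu_j+\mu_k)(A_{jk}-A'_{jk})$. The derivative of $\bigwedge^lg$ in this direction is $f^{\dagger}G_l$. This bounds $fU-Uf$.
\qed

\subsection{Harmonic bundles on discs}

Let $(E_i,f_i\,dz,h_i)$ be a sequence of harmonic bundles of rank $r$ on $\Delta(1)$. Suppose that the eigenvalues $\lambda_1,\ldots,\lambda_r$ of $f_i$ are holomorphic functions, and that each difference $\lambda_j-\lambda_k$ either is uniformly bounded or tends uniformly to $\infty$ with $i$. We define the clusters, $\pi_I$ and $f^{\flat}$ as in (\ref{eq;flat}). The unbounded differences need not be comparable to each other.

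\begin{prop}\label{prop;disc}
After passing to a subsequence, there are holomorphic frames on a disc $\Delta(\rho)$, $\rho=\rho(r)$, in which $h_i$, $f_i^{\flat}$ and the $\pi_I$ converge in $C^{\infty}$. The limit is a harmonic bundle, and the limits of the $\pi_I$ are self-adjoint.
\end{prop}
\pf
We use induction on the number of clusters, and we drop the index $i$. Adding a scalar function to $f$ changes neither the equation nor $f^{\flat}$, so we assume $\tr f=0$. If there is one cluster, the claim follows from (F1) and (F2).

Otherwise $M:=\max|\lambda_j(0)-\lambda_k(0)|$ tends to $\infty$. Along a subsequence, we can divide the indices into two non-empty sets $J$ and $J'$ such that $|\lambda_j(0)-\lambda_k(0)|\geq M/r$ for $j\in J$ and $k\in J'$. Both sets are unions of clusters. Put $\eta:=1/(10r^2)$. For indices in different clusters, $\log|\lambda_j-\lambda_k|$ is a positive harmonic function. By Harnack's inequality, there is $\rho_1=\rho_1(r)$ such that on $\Delta(\rho_1)$ all the differences are at most $M^{1+\eta}$, and those between $J$ and $J'$ are at least $M^{1-\eta}$. By (F1), $|f|_h\leq CM^{1+\eta}$ on $\Delta(\rho_1/2)$.

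Let $E=E_J\oplus E_{J'}$ be the spectral decomposition, and let $\pi$ be the projection to $E_J$. With respect to $E_J\oplus E_J^{\bot}$, we write
\[
 f=\begin{pmatrix}f_1&\beta\\0&f_2\end{pmatrix},\qquad
 \pi=\begin{pmatrix}1&\sigma\\0&0\end{pmatrix}.
\]
The operator $T(\sigma)=f_1\sigma-\sigma f_2$ has norm at most $CM^{1+\eta}$, and its eigenvalues have modulus at least $M^{1-\eta}$. By Cramer's rule, $\|T^{-1}\|\leq CM^{-1+2r^2\eta}\leq M^{-3/4}$. The relation $[f,\pi]=0$ says that $T(\sigma)=\beta$, and so $|\sigma|\leq M$. The upper right block of $[f^{\dagger},\pi]$ is $T^{\dagger}(\sigma)$. Since $|\pi|^2-|\sigma|^2$ is constant, (\ref{eq;Bochner}) gives
\[
 \del_z\del_{\zbar}|\sigma|^2\geq M^{3/2}|\sigma|^2\qquad\mbox{on }\Delta(\rho_1/2).
\]
Comparison with $M^2\exp\bigl(M^{3/4}(|z|^2-\rho_1^2/4)\bigr)$ shows that $|\sigma|\leq e^{-\sqrt M}$ for $|z|\leq\rho_1/4$, when $M$ is large.

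By (F3), there are harmonic metrics of $E_J$ and $E_{J'}$ on $\Delta(\rho_1/4)$ whose boundary values are the restrictions of $h$. Let $h'$ be their orthogonal sum. By (\ref{eq;Bochner}), the function $\tr(h'^{-1}h)+\tr(h^{-1}h')-2r$ is subharmonic. Hence $h'^{-1}h=1+O(e^{-\sqrt M})$.

By induction, there are frames on a smaller disc in which $h'$, $f^{\flat}$ and the $\pi_I$ converge to a limit of the required kind. In these frames $h-h'=O(e^{-\sqrt M})$. Each derivative of $h$ is bounded by a power of $M$. Indeed, we can apply (F2) to rescaled discs of radius $M^{-2}$, and the resulting frames differ from ours by bounded holomorphic matrices. By interpolation, $h-h'\to0$ in $C^{\infty}$.
\qed

\subsection{Harmonic bundles on annuli}

On the annulus $\{e^{-L}\leq|x|\leq1\}$ we use the metric $|dx/x|^2$ and the functions
\[
 \tau:=-\log|x|,\qquad d:=\min(\tau,L-\tau).
\]

\begin{prop}\label{prop;neck}
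Let $(E,\theta,h)$ be a harmonic bundle on the annulus. Suppose that the eigenvalues of $\theta/(dx/x)$ are holomorphic in $x^{1/q}$, and that the modulus of each difference is either everywhere at most $A$ or everywhere at least $A^{-1}$. Then $|R(h)|\leq Cd^{-2}$ wherever $d\geq C$, with $C=C(r,A)$.
\end{prop}
\pf
Otherwise there are such bundles, and points $x_i$ with $d_i:=d(x_i)\to\infty$ and $d_i^2|R(h_i)|(x_i)\to\infty$. Pull back by $x=x_i\exp(d_iz/2)$, $z\in\Delta(1)$. This multiplies the differences by $d_i/2$. Those of the second kind now tend uniformly to $\infty$. By the Laurent expansion, a difference of the first kind becomes a constant plus $O(d_ie^{-d_i/(2q)})$. Along a subsequence, it is bounded or tends uniformly to $\infty$. Proposition \ref{prop;disc} then bounds the curvature at $z=0$, a contradiction.
\qed

For a holomorphic frame $e=(e_j)$ and $a\in\R^r$, let $k(e,a)$ denote the flat metric for which $e$ is orthogonal and $|e_j|=|x|^{a_j}$.

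\begin{lem}\label{lem;flat}
Let $h$ be a metric of a holomorphic bundle on the annulus with $|R(h)|\leq A(1+d)^{-2}$. There are a holomorphic frame $e$ and $a\in[0,1]^r$ such that
\begin{equation}\label{eq;flatcomp}
 C^{-1}(1+d)^{-C}k(e,a)\leq h\leq C(1+d)^{C}k(e,a),\qquad C=C(r,A).
\end{equation}
The same holds on the punctured disc, with $d=\tau$.
\end{lem}
\pf
By (F3), there is a flat metric $k$ with the same boundary values as $h$. Diagonalizing its monodromy, we find $k=k(e,a)$ for some $e$ and $a$. Apply (\ref{eq;sub}) with $f=0$ and $l=1$. By the maximum principle, $\log\tr(k^{-1}h)$ and $\log\tr(h^{-1}k)$ are at most $\log r+C\log(1+d)$. For the punctured disc, let $L\to\infty$ and take a subsequence.
\qed

\section{Models}\label{section;models}

\subsection{The base}

We treat two situations together.
\begin{description}
\item[(A)] $B$ is a disc around $0$, and $\K$ is the field of convergent Laurent series.
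\item[(B)] $B$ is a smooth projective variety, and $\K$ is its function field.
\end{description}
We fix a valuation ring $\cO\supset\C$ of $\Kbar$, with maximal ideal $\gm$ and residue field $\C$. In (A), $\Kbar$ is the field of convergent Puiseux series, and $\cO$ consists of those without negative powers. In (B), $\cO$ is arbitrary, and $0\in B$ denotes its centre.

A base change means taking a root of $s$ in (A). In (B), it means passing to a smooth projective variety generically finite over $B$, with function field in $\Kbar$, and to the centre of $\cO$ on it. Finitely many algebraic objects over $\cO$ become defined near $0$ after a base change. In particular, for a given $c\in\Kbar$, we can arrange that $c$ either is holomorphic at $0$ or tends to $\infty$. We make such base changes without comment.

We write $B^{\circ}$ for the punctured disc in (A), and for a sufficiently small dense Zariski open subset in (B). Parameters $b$ are taken in $B^{\circ}$, and ``uniformly'' refers to all such $b$ near $0$.

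Let $(E,\theta)$ be a Higgs bundle of rank $r$ on a smooth projective geometrically connected curve $X$ over $\K$. We assume that each $(E_b,\theta_b)$ has a harmonic metric $h_b$. No regularity of $h_b$ in $b$ is needed.

\subsection{Prepared models}

A {\em model} is a flat family $\cX\subset B\times\PP^N$, defined near $0$, with generic fibre $X$ and nodal fibre $X_0$. Let $X_0^{\circ}$ be the smooth part of $X_0$, and let $\omega$ be the Fubini--Study form. Near a point of $X_0^{\circ}$, we have a fibre coordinate $z$ which is a rational function. Near a node, we have \'etale coordinates with $xy=\nu$, $\nu\in\gm$. After scaling them, the {\em neck} $\{|x|,|y|\leq1\}$ of $X_b$ is an annulus as in \S\ref{section;local}, with $L=-\log|\nu(b)|$.

A model is {\em prepared} if the following conditions hold uniformly.
\begin{description}
\item[(P1)] Near each point of $X_0^{\circ}$, one of two cases occurs. Either the eigenvalues of $\theta/dz$ are bounded, or they are single-valued holomorphic functions of $(z,b)$, each of whose differences is bounded or tends uniformly to $\infty$ as $b\to0$.
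\item[(P2)] On each neck, the hypothesis of Proposition \ref{prop;neck} holds.
\item[(P3)] For each node, with a suitable naming of $x$ and $y$, there are smooth functions $\varphi_b$ on $X_b$ such that $\sqrt{-1}\del\delbar\varphi_b\geq-C\omega$ on $X_b$, and $|\varphi_b-\log|x|^2|\leq C$ near the node.
\end{description}

\begin{prop}\label{prop;model}
After a base change, any model is dominated by a prepared one. The two are isomorphic away from the nodes of the given model and the limits of the discriminant points.
\end{prop}
\pf
We use stable reduction for pointed curves over $\cO$ \cite{Knu}. Marking general points on the components makes the given model stable. We also mark the discriminant points, which then specialize to distinct smooth points. Further marked points will be of two kinds.
\begin{itemize}
\item A point $z=\rho\in\gm$ near a marked point $z=0$ creates a rational component with coordinate $z/\rho$.
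\item A point $x=\rho$ in a neck, with $\rho,\nu/\rho\in\gm$, cuts it into two necks with coordinates $(x,\rho/x)$ and $(x/\rho,y)$.
\end{itemize}

Near a discriminant point $z=0$, the eigenvalues of $\theta/dz$ are $O(|c|)$ for some $c\in\K$. We mark $z=\rho$, where $\rho\neq0$ and $\rho,c\rho\in\gm$. The eigenvalues are bounded along the new component, and this component now carries the discriminant point.

Consider a point of $X_0^{\circ}$ which is not a limit of discriminant points. We may assume that $B\setminus B^{\circ}$ has normal crossings. The eigenvalues are unramified and of moderate growth on the product of a disc with $B^{\circ}$. They become meromorphic after we take $q$-th roots of the boundary coordinates. A non-zero difference has no zeros or poles over $B^{\circ}$, and so it has the form
\begin{equation}\label{eq;unit}
 c(b)\cdot(\mbox{a unit}),\qquad c\in\K.
\end{equation}
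Up to units, the functions $c$ are locally constant along $X_0^{\circ}$, so only finitely many occur. We obtain (P1). The same argument will give (P1) after the subdivisions below.

The necks contain no discriminant points. Hence the eigenvalues of $\theta/(dx/x)$ on a neck are holomorphic in $\xi=x^{1/q}$, and a non-zero difference $\delta$ has no zeros. By (\ref{eq;unit}), the derivative of $\log\delta$ is uniformly bounded on the two boundary circles. Let $m$ be the winding number of $\delta$. The holomorphic function $\log(\delta\xi^{-m})$ has bounded oscillation on both circles, and it has the same mean on both. By the maximum principle, $|\delta|$ is uniformly comparable to $|c||x|^{m/q}$ for some $c\in\K$.

If $m=0$, then $|\delta|$ is bounded above or below. If $m\neq0$, put $\rho:=c^{-q/m}$, so that $|\delta|$ is comparable to $|x/\rho|^{m/q}$. It is again bounded above or below, unless $\rho,\nu/\rho\in\gm$. In that case we mark $x=\rho$. Doing so for all the differences gives (P2).

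Finally, we bisect each neck by marking $x=\sqrt\nu$. This preserves (P2). For both halves, we take $\varphi_b=\chi\log(|x|^2+|y|^2)$, where $x,y$ are the coordinates before the bisection, and $\chi$ is a fixed cut-off function equal to $1$ near the old node. This gives (P3).
\qed

From now on the model is prepared. By (P1), the clusters form a finite covering $\Sigma\to X_0^{\circ}$, and $\theta^{\flat}$ is defined near $X_0^{\circ}$.

\begin{cor}\label{cor;compact}
Any sequence $b_i\to0$ has a subsequence such that, near each point of $X_0^{\circ}$, $(h_{b_i},\theta^{\flat},\pi_I)$ converges in suitable holomorphic frames. The limits glue to the direct image of a harmonic bundle on $\Sigma$. Moreover, we have uniformly
\[
 |R(h_b)|\leq C(1+d)^{-2}\ \mbox{ on the necks},\qquad \int_{X_b}|R(h_b)|\leq C.
\]
\end{cor}
\pf
Use (F1) and (F2) in the first case of (P1), and Proposition \ref{prop;disc} in the second. The transition matrices and their inverses are bounded, so they converge along a diagonal subsequence. It follows that the curvature is uniformly bounded near each compact subset of $X_0^{\circ}$. Proposition \ref{prop;neck} gives the rest.
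\qed

In this situation we say that the harmonic bundles converge along the subsequence. By patching the local identifications and taking unitary factors, we obtain convergence up to unitary gauge transformations, in any $C^{\infty}$-trivialization of $\cX$ near a compact subset of $X_0^{\circ}$.

\section{Limiting configurations}

\subsection{Filtered bundles}\label{subsection;filtered}

For a metric $h$ on a punctured disc, let $\cP^h_{\alpha}$ consist of the holomorphic sections of norm $O(|x|^{-\alpha-\epsilon})$ for all $\epsilon>0$. The jumps of this filtration are its parabolic weights. We write $\cP_{\ast}(e,a)$ for the filtration of $k(e,a)$. Explicitly, $\cP_{\alpha}(e,a)$ is generated by the sections $x^{-\lfloor\alpha+a_j\rfloor}e_j$. Two filtrations are {\em $\epsilon$-close} if $\cP_{\alpha}\subset\cP'_{\alpha+\epsilon}$ and $\cP'_{\alpha}\subset\cP_{\alpha+\epsilon}$ for all $\alpha$.

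A harmonic bundle on a punctured compact curve is {\em wild} if the characteristic polynomial of its Higgs field is meromorphic at the punctures. A filtered Higgs bundle is {\em good} if, after a local ramified pull back, it is a direct sum of filtered bundles on each of which the Higgs field is logarithmic up to a scalar meromorphic form. We use the following correspondence \cite{S90,BB,Moc2}; see also \cite[\S3.1]{Moc}.
\begin{description}
\item[(KH)] The filtered Higgs bundle of a wild harmonic bundle is good and polystable of degree $0$. Conversely, any good polystable filtered Higgs bundle of degree $0$ comes from a harmonic metric, unique up to automorphisms.
\end{description}

As in the introduction, a limiting configuration $\cL=(E_0,\theta_0,\pi_I,h_0)$ on $X_0^{\circ}$ is the direct image of a wild harmonic bundle on $\Sigma$. At each end of $X_0^{\circ}$, the eigenvalues of $\theta_0$ are meromorphic in $x^{1/q}$. Hence $|R(h_0)|=O(\tau^{-2})$ by Proposition \ref{prop;neck}, and Lemma \ref{lem;flat} applies to $h_0$. It follows that, if $\cP^{h_0}_{\ast}$ is $\epsilon$-close to $\cP_{\ast}(e,a)$ with $\epsilon>0$, then near the end
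\begin{equation}\label{eq;close}
 |x|^{3\epsilon}k(e,a)\leq h_0\leq|x|^{-3\epsilon}k(e,a).
\end{equation}

\subsection{Atlases and extensions}\label{subsection;atlas}

A {\em chart} is a small coordinate neighbourhood in $\cX$ of a point of $X_0$. It meets $X_0$ in a disc, or in two discs joined at a node. We cover $X_0$ by finitely many charts, so that each node lies in the closure of only one of them. The intersections of these charts with each other and with $X_0^{\circ}$ have finitely many components, because the discs have real analytic boundaries.

An {\em atlas} of $E_b$ consists of a holomorphic frame $e=(e_j)$ on each chart, together with numbers $c_1,\ldots,c_r\in\C^{\ast}$ for each node. On a nodal chart, we use the frame $e$ near the branch with coordinate $x$, and the frame $e/c:=(e_j/c_j)$ near the branch with coordinate $y$. The {\em weights} of the atlas are $a_j:=\log|c_j|/\log|\nu(b)|$.

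A sequence of atlases, with $b_i\to0$, {\em converges} if the following holds.
\begin{itemize}
\item The transition matrices, and the matrices of $\theta^{\flat}$ and $\pi_I$, converge locally uniformly along $X_0^{\circ}$.
\item The weights converge.
\end{itemize}
Its {\em central fibre} is the resulting triple $(E_0,\theta_0,\pi_I)$ on $X_0^{\circ}$, with the filtrations $\cP_{\ast}(e,a)$ and $\cP_{\ast}(e/c,-a)$ at the two ends of each node. Here $e$, $e/c$ and $a$ denote the limits.

In (A), an {\em extension} of $E$ is a family of atlases given by rational sections of $E$ over $\Kbar$ and by $c_j\in\Kbar^{\ast}$, which converges as $s\to0$. Its weights are $\ord c_j/\ord\nu$.

A limiting configuration is {\em $\epsilon$-close} to a central fibre if there is an isomorphism of the triples under which the filtrations are $\epsilon$-close at every end.

\subsection{Atlases of bounded degree}

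\begin{prop}\label{prop;Runge}
Each $p\in X_0$ has a neighbourhood $W$ in $\cX$, and a divisor $D_p$ on $X$ whose closure misses $W$, with the following property. For all $b$ near $0$, there are $e_1,\ldots,e_r\in H^0(X_b,E_b(D_{p}))$ which form a frame on $W\cap X_b$. If $p$ is smooth, its Gram matrix for $h_b$ and the inverse are uniformly bounded. If $p$ is a node, {\rm(\ref{eq;flatcomp})} holds uniformly for $h_b$, with some $a=a(b)\in[0,1]^r$.
\end{prop}
\pf
On each neck, take the flat metric of Lemma \ref{lem;flat}, and join it to $h_b$ with fixed cut-off functions near the two boundary circles. The resulting metric $\tilde h$ on $E_b$ is flat near the nodes. By Corollary \ref{cor;compact}, $|R(\tilde h)|\leq C\omega$ on $X_b$.

We first have a local frame $e^0$ with the required bounds. At a node it comes from Lemma \ref{lem;flat}. At a smooth point it comes from the same argument on a disc, and we then put $a_j=0$ and $\varphi_b=0$. It remains to approximate each $e^0_j$ by a global section.

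Choose affine coordinates $w$ on $\PP^N$ centred at $p$, and a rational section $\eta$ of the relative dualizing sheaf which generates it at $p$. Take $\rho$ so small that, on $\cX\cap\{|w|\leq3\rho\}$, the frame $e^0$ is defined, $\eta$ is a generator, and $\tilde h$ is flat if $p$ is a node. Let $\chi$ be a cut-off function supported in this set and equal to $1$ for $|w|\leq2\rho$. On the affine curve $X_b\cap\C^N$, we use the weight
\[
 \Phi:=m\log(|w|^2+\rho^2)+m_0\log(1+|w|^2)+a_j\varphi_b .
\]
By (P3), we can fix an integer $m_0$ such that $\sqrt{-1}\bigl(R(\tilde h)+\del\delbar\Phi\bigr)\geq\omega$ for all $m\geq0$. Under this inequality, H\"ormander's theorem \cite[Chapter VIII, Theorem 6.1]{Dem} gives an $E_b$-valued $(1,0)$-form $v$ such that
\[
 \delbar v=\delbar(\chi e^0_j\eta),\qquad
 \int|v|^2e^{-\Phi}\omega\leq\int|\delbar(\chi e^0_j\eta)|^2e^{-\Phi}\omega\leq C(5\rho^2)^{-m}.
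\]
The last step uses that $|e^0_j|^2e^{-a_j\varphi_b}$ is bounded, and that the support of $d\chi$ stays away from the nodes.

On $\{|w|\leq\rho\}$, the section $v/\eta$ is holomorphic, and we obtain
\[
 \int_{|w|\leq\rho}|v/\eta|_{\tilde h}^2\,e^{-a_j\varphi_b}\,|\eta\wedge\overline\eta|\leq C(2/5)^m.
\]
Here $\eta$ is a unit times $dz$ or $dx/x$. We apply the mean value inequality on discs of a fixed radius in $z$ or $\log x$. It gives $|v/\eta|_{\tilde h}\leq C(2/5)^{m/2}|e_j^0|_{\tilde h}$ on $W:=\{|w|<\rho/2\}$, with $C$ independent of $b$ and $m$.

Fix a large integer $m$. The sections $e_j:=\chi e_j^0-v/\eta$ then satisfy the required bounds. By the $L^2$-estimate, the poles of $e_j\eta$ are bounded by $(m+m_0)H$, where $H$ is the hyperplane section at infinity. We take $D_p:=(m+m_0)H+\operatorname{div}\eta$.
\qed

We fix a finite covering of $X_0$ by charts, each relatively compact in one of these sets $W$. Let $Y\to B^{\circ}$ be the space whose fibre $Y_b$ consists of an $r$-tuple in $H^0(X_b,E_b(D_p))$ for each chart, and of $c\in(\C^{\ast})^r$ for each node. Choosing bases over $\K$, we regard $Y$ as a Zariski open subset of an affine space over $B^{\circ}$. The frames of Proposition \ref{prop;Runge}, with $c_j:=|\nu(b)|^{a_j(b)}$, give an atlas $\sigma(b)\in Y_b$ for each $b$ near $0$.

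\subsection{Transfer of convergence}

\begin{lem}\label{lem;jets}
Fix an integer $n$.
\begin{itemize}
\item[\rm(a)] Consider holomorphic functions on a disc, each of which is constant or takes no value more than $n$ times. If their $n$-jets at one point are bounded, they are locally bounded.
\item[\rm(b)] Consider the holomorphic functions $g$ on a disc which satisfy a non-zero polynomial equation of degree at most $n$ in $(z,g)$. This class is closed under locally uniform limits. There is $n'=n'(n)\geq n$ such that a member is determined by its $n'$-jet at any one point.
\end{itemize}
\end{lem}
\pf
Part (a) is Cartwright's theorem on multivalent functions \cite[Chapter 2]{Hay}. In (b), closedness follows by normalizing the equations and taking a limit. The difference $g$ of two members satisfies a non-zero equation $P(z,g)=0$ of bounded degree, obtained as a resultant. If $g\neq0$, we may assume that $P(z,0)\neq0$. Then $g$ divides $P(z,0)$, which bounds its order of vanishing.
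\qed

On each chart, we express $\theta^{\flat}$ by means of the generator $\eta$. For a point of $Y_b$ whose determinants are not identically zero, we consider the entries of the transition matrices and of the matrices of $\theta^{\flat}$ and $\pi_I$. We call them the {\em coefficients}. They are branches of meromorphic functions on the covering of $X_b$ which splits the characteristic polynomial of $\theta_b$. Their degrees are bounded independently of the point of $Y$. Hence they satisfy the valence condition of (a), and the condition of (b) for a rational coordinate $z$, with a uniform $n$.

\begin{lem}\label{lem;limit}
Any sequence $b_i\to0$ has a subsequence along which the harmonic bundles converge to a limiting configuration $\cL$, and the atlases $\sigma(b_i)$ converge. Their central fibre is $\cL$ with its filtrations $\cP^{h_0}_{\ast}$.
\end{lem}
\pf
The frames of $\sigma(b_i)$ have Gram matrices which are locally bounded along $X_0^{\circ}$, with locally bounded inverses. For the frames $e/c$, note that $|x|^{a_j}/c_j=|y|^{-a_j}$. So they differ from the frames of Corollary \ref{cor;compact} by holomorphic matrices which converge along a subsequence to invertible ones. The limit of (\ref{eq;flatcomp}) identifies the filtrations. By Lemma \ref{lem;jets}(b), the limits of the coefficients are algebraic functions. Hence the limit is wild.
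\qed

We next record finitely many algebraic invariants of a point of $Y$. For any two charts, possibly equal, and for each component of their intersection with $X_0^{\circ}$, choose a section of $\cX$ through a general point of that component, and a rational fibre coordinate there. Let $F$ be the map which records the following.
\begin{itemize}
\item For each chart, the zero divisor of the section $e_1\wedge\cdots\wedge e_r$ of $\det(E_b(D_p))$, as a point of a symmetric power of $\PP^N$.
\item The $n'$-jets, at each chosen section, of the coefficients belonging to its charts. We regard their components as points of $\PP^1$.
\end{itemize}
After a base change, $F$ is defined over $\K$. We shrink $Y$ to the open set where the determinant for each chart does not vanish at the sections chosen for that chart. This set contains the points $\sigma(b)$, and $F$ is a morphism from it to a complex projective variety. For an integer $k\geq1$, let $F_k$ consist of $F$ and of all the functions $c_j^k/\nu^l$, $-1\leq l\leq k+1$, with values in $\PP^1$.

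\begin{prop}\label{prop;transfer}
Let $b_i$ be a subsequence as in Lemma {\rm\ref{lem;limit}} for which $F_k(\sigma(b_i))$ converges. Let $b_i'\to0$ and $\sigma_i'\in Y_{b_i'}$, and suppose that $F_k(\sigma_i')$ has the same limit. Then $\sigma'_i$ is an atlas for large $i$, and its coefficients have the same limits as those of $\sigma(b_i)$. Its weights are eventually within $1/k$ of the limit weights of $\sigma(b_i)$.
\end{prop}
\pf
For each chart, the limit of the zero divisors misses the open set $W$. So for large $i$, the sections in $\sigma_i'$ form a frame on the smaller chart, and the coefficients are holomorphic where they are to be compared.

Near a chosen section, a coefficient of $\sigma_i'$ is locally bounded by Lemma \ref{lem;jets}(a). By (b), each of its limits equals the limit of the corresponding coefficient of $\sigma(b_i)$. By (a) and Vitali's theorem, the convergence spreads along chains of discs to the whole component.

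Let $\alpha_j\in[0,1]$ be a limit weight of $\sigma(b_i)$. Along both sequences, $c_j^k/\nu^l$ tends to $0$ if $l<k\alpha_j$, and to $\infty$ if $l>k\alpha_j$. This gives the last claim.
\qed

\section{Convergence to the limiting configurations}

\subsection{Statements}

\begin{thm}\label{thm;arc}
In situation {\rm(A)}, let $\cX$ be a prepared model.
\begin{itemize}
\item[\rm(1)] Up to isomorphism, there is a unique limiting configuration $\cL$ on $X_0^{\circ}$ which, for every $\epsilon>0$, is $\epsilon$-close to the central fibre of an extension.
\item[\rm(2)] As $s\to0$, $(E_s,\nabla_{h_s},\theta_s^{\flat},\pi_I)$ converges to $\cL$ in the $C^{\infty}$-sense on compact subsets of $X_0^{\circ}$, up to unitary gauge transformations.
\item[\rm(3)] The parabolic weights of $\cL$ are rational.
\end{itemize}
\end{thm}

Together with Proposition \ref{prop;model}, this gives Theorems \ref{thm;A} and \ref{thm;B}.

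For $S$ as in Theorem \ref{thm;C}, consider the inverse limit of the spaces $\Sbar(\C)$ over all projective birational models $\Sbar$. It is compact, and it maps onto each $\Sbar(\C)$. Its points are the valuation rings of $\C(S)$ over $\C$ with residue field $\C$. Finitely many models are dominated by a common one. So Theorem \ref{thm;C} follows by compactness from the next statement.

\begin{thm}\label{thm;ZR}
For any such valuation ring and any $\epsilon>0$, there exist a dense Zariski open subset $S^{\circ}\subset S$, a projective compactification $\Sbar$ of it, and a neighbourhood $V\subset\Sbar$ of the centre of the valuation, such that $\dist(p,p')<\epsilon$ for $p,p'\in V\cap S^{\circ}$.
\end{thm}

\subsection{Comparison with approximate solutions}

For two limiting configurations and a compact subsurface $Z\subset X_0^{\circ}$, we set
\[
 \dist_Z(\cL,\cL'):=\inf_U\int_Z\Bigl(|\nabla U|+|\theta_0'U-U\theta_0|+\sum_I|\pi_I'U-U\pi_I|\Bigr)\,\omega,
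\]
where $U$ runs through the smooth unitary isomorphisms over $Z$.

If $\dist_Z(\cL,\cL')=0$ for all $Z$, then $\cL\simeq\cL'$. Indeed, a minimizing sequence for an exhaustion is locally bounded in $W^{1,1}$. A subsequence converges almost everywhere to a unitary map which is parallel, hence smooth, and which intertwines the other data.

\begin{prop}\label{prop;comparison}
Suppose that the harmonic bundles converge to $\cL'$ along $b_i\to0$. Suppose that a limiting configuration $\cL$ is $\epsilon$-close, $0<\epsilon\leq1$, to the central fibre of a convergent sequence of atlases of the $E_{b_i}$. Then
\[
 \dist_Z(\cL,\cL')\leq C_Z\sqrt{\epsilon},
\]
where $C_Z$ depends only on $Z$, $r$ and the model.
\end{prop}
\pf
We write $X_i$, $E_i$, $h_i$ for the objects over $b_i$, and $h_0$ for the metric of $\cL$.

\paragraph{Approximate solutions.}
On each smooth chart, define a metric of $E_i$ by giving its frame the Gram matrix which $h_0$ has in the limit frame, as a function of $z$. On a nodal chart, the same procedure with $(e,x)$ and $(e/c,y)$ gives two metrics $h^x$ and $h^y$.

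Take a large $T$, and let $X_i(T)$ be the complement of the parts $\{d>T\}$ of the necks. A fixed partition of unity gives a metric $h_i'$ on $X_i(T)$, equal to $h^x$ or $h^y$ near the boundary circles. It converges to $h_0$ in the frames of the atlases.

Locally on $X_i(T)$, let $f$ be $\theta^{\flat}/dz$ or $\theta^{\flat}/dz+\pi_I$. Both $\cL$ and $\cL'$ are harmonic, and their projections $\pi_I$ are self-adjoint and commute with the Higgs fields. Hence
\begin{equation}\label{eq;error}
 \gF(h_i',f)\to0,\qquad \gF(h_i,f)\to0\qquad\mbox{uniformly on }X_i(T).
\end{equation}
On $\{d\geq T\}$, the curvatures of $h^x$, $h^y$ and $h_i$ are $O(d^{-2})$, independently of $i$ and $T$. By (\ref{eq;close}) and the definition of the weights, we have there $e^{-4\epsilon L}h^y\leq h^x\leq e^{4\epsilon L}h^y$ for large $i$.

\paragraph{An almost subharmonic function.}
Fix $l$. On $X_i(T)$, let $u$ be the function $u_l$ of Lemma \ref{lem;polar} for $(h_i',h_i)$. On a neck, let $u^x$ and $u^y$ be the functions for $(h^x,h_i)$ and $(h^y,h_i)$. They differ by at most $4r\epsilon L$. For $T\leq\tau\leq L-T$, we set
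\[
 u:=\max\bigl\{u^x-5r\epsilon(\tau-T),\ u^y-5r\epsilon(L-T-\tau)\bigr\}.
\]
For large $i$, the first term is the larger near $\tau=T$, and the second is the larger near $\tau=L-T$. So $u$ is a Lipschitz function on the closed surface $X_i$.

We regard its Laplacian $\Delta u$ as a measure. We apply (\ref{eq;sub}), with $f=0$ on $\{d\geq T\}$ and with (\ref{eq;error}) on $X_i(T)$. We obtain a positive measure $\mu$ such that $\Delta u+\mu\geq0$ on $X_i$, and such that $\Delta u+\mu$ dominates $Q_l\,|dz|^2$ on $X_i(T)$ for each of our choices of $f$.

The mass of $\mu$ has three parts. The circles $\{d=T\}$ contribute at most $C\epsilon$, where $C$ depends only on $r$ and the number of nodes. The necks contribute $O(1/T)$, and $X_i(T)$ contributes $o(1)$ as $i\to\infty$. We first take $T$ large, so that in particular $X_i(T)$ contains a fixed neighbourhood of $Z$, and then $i$ large. The mass is then at most $m:=(C+1)\epsilon$.

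\paragraph{Integral estimates.}
Let $V$ be one of finitely many fixed coordinate discs covering $Z$. Since $\Delta u$ has total integral $0$,
\begin{equation}\label{eq;Q}
 \int_VQ_l\leq m.
\end{equation}
We also claim that
\begin{equation}\label{eq;du}
 \int_V|du|\leq C_Vm.
\end{equation}
We use the truncation argument of \cite{BG}. Subtract from $u$ a median of $u$ on $V$, and let $v_n:=\max(-n,\min(u,n))$ for $n>0$. Then
\[
 \int_{X_i}|dv_n|^2=-\int_{X_i}(v_n+n)\,\Delta u\leq2nm.
\]
By the Sobolev--Poincar\'e inequality, $\|v_n\|^2_{L^4(V)}\leq C_Vnm$. Hence the area of $V\cap\{|u|\geq n\}$ is at most $C_Vm^2n^{-2}$. By the Cauchy--Schwarz inequality, the integral of $|du|$ over $V\cap\{n\leq|u|<2n\}$ is at most $C_Vm^{3/2}n^{-1/2}$, and its integral over $V\cap\{|u|<m\}$ is at most $C_Vm$. Summing over $n=m,2m,4m,\ldots$ gives (\ref{eq;du}).

Let $U_i:(E_i,h_i')\to(E_i,h_i)$ be the unitary factor of the identity. By (\ref{eq;polar}), (\ref{eq;Q}) and (\ref{eq;du}), the $L^1$-norms over $Z$ of $\nabla U_i$, $[\theta^{\flat},U_i]$ and $[\pi_I,U_i]$ are at most $C_Z\sqrt\epsilon$. The source converges to $\cL$ and the target converges to $\cL'$, which proves the proposition.
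\qed

\subsection{Proof of Theorem \ref{thm;arc}}

\subsubsection{Existence, uniqueness and convergence}\label{subsection;exist}

Take a sequence $s_i\to0$ and a limit $\cL$ as in Lemma \ref{lem;limit}. By a diagonal argument, we may assume that $F_k(\sigma(s_i))$ has a limit $\zeta_k$ for every $k$.

Fix $k$, and let $P$ be the projective target of $F_k$. The graph of $F_k$ is a difference $\Gamma\setminus\Gamma'$ of closed analytic subsets of $B\times\PP^n\times P$, where $\PP^n$ compactifies the affine space containing the fibres of $Y$. The sequence shows that its closure contains a point over $(0,\zeta_k)$. By the curve selection lemma, there is a germ of a complex curve in $\Gamma$ which meets $\Gamma'$ only at this point. The function $s$ is non-constant on this germ. So the germ defines a point $\sigma\in Y(\Kbar)$ such that $F_k(\sigma)\to\zeta_k$ as $s\to0$.

By Proposition \ref{prop;transfer}, $\sigma$ is an extension. Its central fibre has the same triple and the same frames at the ends as that of the $\sigma(s_i)$, and its weights differ by at most $1/k$. Thus $\cL$ has the property in (1).

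Now let $\cL$ be any limiting configuration with this property, and let $\cL'$ be the limit along any sequence $s_i'\to0$. We can evaluate an extension at the $s_i'$, after choosing roots. Proposition \ref{prop;comparison} gives $\dist_Z(\cL,\cL')=0$ for all $Z$, and hence $\cL\simeq\cL'$. This proves the uniqueness in (1). It also shows that every sequence has a subsequence converging to $\cL$, which is (2).

\subsubsection{Rationality of the weights}

Let $\alpha$ be the vector of the limit weights of the $\sigma(s_i)$, over all the nodes. Let $\Omega$ be the set of the weight vectors of the points $\sigma\in Y(\Kbar)$ for which $F_1(\sigma)$ specializes to $\zeta_1$. All these points are extensions, with the same central triple and the same frames at the ends. We may include $F_1$ in each $F_k$, so \S\ref{subsection;exist} shows that $\alpha$ lies in the closure $\overline\Omega$.

The condition on $\sigma$ is definable in the algebraically closed valued field $\Kbar$. By quantifier elimination for such fields \cite{vdD}, the image under $\ord$ of a definable subset of $(\Kbar^{\ast})^n$ is a finite Boolean combination of rational half-spaces in $\mathbb{Q}^n$. Hence $\overline\Omega$ is a finite union of closed rational polyhedra.

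Let $\Lambda$ be the smallest real affine subspace which is defined over $\mathbb{Q}$ and contains $\alpha$. A rational affine inequality which holds at $\alpha$ is either strict there or an equality on all of $\Lambda$. Therefore every $\alpha'\in\Lambda$ close to $\alpha$ belongs to $\overline\Omega$.

For such an $\alpha'$, define filtrations $\cP'_{\ast}$ of $E_0$ by the same frames at the ends, with weights $\alpha'$. We claim that they come from a limiting configuration with the same triple. Every relation $\alpha_j-\alpha_l\in q^{-1}\Z$ also holds for $\alpha'$, with the same value. So at each end there is an increasing homeomorphism $\kappa$ of $\R$, close to the identity and commuting with translation by $1/q$, such that $\cP'_{\kappa(\beta)}=\cP^{h_0}_{\beta}$.

The ramification indices of $\Sigma$ at its punctures divide $q$. Hence $\cP'_{\ast}$ is the direct image of a filtered Higgs bundle on $\Sigma$, obtained by reindexing that of $\cL$. By (KH), the latter is on each component a sum of good stable filtered Higgs bundles of degree $0$. The reindexed summands keep these three properties.
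\begin{itemize}
\item Goodness is tested after pulling back to the coordinate $x^{1/q}$, and the reindexing does not change the set of lattices there.
\item The degree of a summand is a rational affine function of $\alpha'$ which vanishes at $\alpha$. So it vanishes on $\Lambda$.
\item The degrees of the proper non-zero Higgs subbundles of a summand are negative and take finitely many values modulo $\Z$. They change by $O(|\alpha'-\alpha|)$, uniformly in the subbundle, and so they remain negative.
\end{itemize}
Now (KH) gives the claimed limiting configuration $\cL'$.

Since $\alpha'\in\overline\Omega$, it has the property in (1), and so $\cL'\simeq\cL$. In particular, each $\alpha_j'$ is congruent modulo $\Z$ to some $\alpha_l$. For $\alpha'$ close to $\alpha$, this forces $\alpha'=\alpha$. Thus $\Lambda$ is a point, and $\alpha$ is rational. The proof of Theorem \ref{thm;arc} is complete.
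\qed

\subsection{Proof of Theorem \ref{thm;ZR}}

The following lemma takes the place of curve selection.

\begin{lem}\label{lem;Chow}
Let $Y\to S$ be a dominant morphism of irreducible varieties, and let $F:Y\to P$ be a morphism to a projective variety. There exist a dense Zariski open subset $S^{\circ}$ and a projective compactification $\Sbar$ of it with the following property. If $p_i,p_i'\in S^{\circ}$ tend to the same point of $\Sbar$, and if $F(\sigma_i)\to\zeta$ with $\sigma_i\in Y_{p_i}$, then there exist $\sigma_i'\in Y_{p_i'}$ such that $F(\sigma_i')\to\zeta$.
\end{lem}
\pf
For general $p$, the closures of the sets $F(Y_p)$ form an algebraic family of cycles in $P$. Let $\Sbar$ be the closure of the graph of the resulting rational map from a compactification of $S$ to the Chow variety. The cycles over $p_i$ and over $p_i'$ have the same limit. Hence their supports have the same Hausdorff limit.
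\qed

Extend the given valuation to an algebraic closure of $\C(S)$. We are in situation (B), with $B$ generically finite over $S$. Starting from the product model, we obtain a prepared model in which $X\setminus D$ is a component of $X_0^{\circ}$, for a finite set $D$. We construct $Y$ and $F_k$ as before.

Let $\rho>0$ be small, and let $Z\subset X$ be the complement of the discs of radius $\rho$ around $D$. Choose $k$ such that $C_Z/\sqrt k<\rho$. We take $S^{\circ}\subset\Sbar$ for which Lemma \ref{lem;Chow} holds in two cases: for $B^{\circ}\to S$ with its inclusion into $B$, and for $Y\to S$ with the map formed by the projection to $B$ and $F_k$. Let $p_0\in\Sbar$ be the centre of the valuation.

Let $p_i,p_i'\in S^{\circ}$ tend to $p_0$. The point $(0,p_0)$ is the centre of $\cO$ on the closure of the graph of $B^{\circ}\to\Sbar$. So some sequence tending to $p_0$ lifts to a sequence tending to $0$. By the first case of the lemma, $p_i$ also lifts to a sequence $b_i\to0$. Pass to a subsequence as in Lemma \ref{lem;limit}, with limit $\cL$, such that $F_k(\sigma(b_i))$ converges.

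By the second case, there are $b_i'\to0$ over $p_i'$, and $\sigma_i'\in Y_{b_i'}$, such that $F_k(\sigma_i')$ has the same limit. Along a further subsequence, the weights of $\sigma_i'$ converge, and the harmonic bundles over $b_i'$ converge to some $\cL'$. Propositions \ref{prop;transfer} and \ref{prop;comparison} give $\dist_Z(\cL,\cL')<\rho$. Hence, for large $i$, there is a unitary isomorphism $U:E_{p_i}\to E_{p_i'}$ over $Z$ with $\int_Z|\nabla U|\leq C\rho$.

It remains to extend $U$ over the discs. The curvatures are uniformly bounded in $L^1(X)$ by Corollary \ref{cor;compact}. On a disc of radius $2\rho$, each of the two connections therefore has a unitary frame in which its connection form has $L^1$-norm at most $C\rho$. To see this, take the radial gauge and average the usual formula over its centre. In these frames, $\int|dU|\leq C$ on some circle of radius between $\rho$ and $2\rho$. We redefine $U$ inside this circle to be constant along the radii. The result is of class $W^{1,1}$, and it shows that $\dist(p_i,p_i')\leq C\rho$.

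Here $C$ is independent of $\rho$, $k$ and the sequences. Choose $\rho$ with $C\rho<\epsilon$. If no neighbourhood $V$ of $p_0$ had the required property, we would find sequences contradicting this bound.
\qed

\subsection{Complement: one compactification is not enough}\label{subsection;example}

Let $X$ have genus $g\geq3$, and let $\phi$ be a holomorphic $1$-form with simple zeros $P_1,\ldots,P_{2g-2}$. Take line bundles $L_1,L_2$ of degree $g-1$, with bases of their fibres at the $P_j$. For $w\in\C$, let $E_w\subset L_1\oplus L_2$ consist of the sections whose value is proportional to $(1,w)$ at $P_1$, and to $(1,1)$ at the other $P_j$. It has degree $0$, and it is preserved by $\theta=\diag(\phi,-\phi)$. The two invariant line subbundles have degree at most $2-g$. So $(E_w,t\theta)$ is a family of stable Higgs bundles over $S=\C^{\ast}\times\C$.

\begin{prop}
For this family, no pair $(S^{\circ},\Sbar)$ satisfies the conclusion of Theorem {\rm\ref{thm;C}} for all $\epsilon$.
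\end{prop}
\pf
Let $H(t,w)$ be the trace of the holonomy of the Chern connection, averaged over the circles of a fixed small annulus around $P_1$. It is continuous on $S$, and it is Lipschitz with respect to $\dist$. If such a pair existed, $H$ would extend continuously from $S^{\circ}$ to $\Sbar$. After blowing up, we may assume that $\Sbar$ is smooth and maps to $\PP^1\times\PP^1$. The inverse image $\Gamma$ of $\{t=\infty\}$ is then connected.

Every point of $\Gamma$ is the end of a meromorphic arc in $S^{\circ}$. Along this arc the clusters have rank one. By Theorems \ref{thm;A} and \ref{thm;B}, the limit is flat and has monodromy of finite order around $P_1$. So $H$ takes only countably many values on $\Gamma$, and it is constant there.

On the other hand, we can compute $H$ at the ends of the rays by Mochizuki's rule \cite[\S1.2.3 and Theorem 5.1]{Moc}. For $w\neq0$, in his notation, we have $\ell_P=1$ for all $P$ and $d_1=d_2$. The weights at $P_1$ are $1/2$, and $H\to-2$. For $w=0$, we have $\ell_{P_1}=0$. The weights at $P_1$ are $0$, and $H\to2$. This is a contradiction.
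\qed

\end{document}
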